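\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gd}{\mathbb{G}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\HFKm}{\mathrm{HFK}^-}
\newcommand{\HFLm}{\mathrm{HFL}^-}
\newcommand{\HFKh}{\widehat{\mathrm{HFK}}}
\newcommand{\HFLh}{\widehat{\mathrm{HFL}}}
\newcommand{\GCm}{\mathrm{GC}^-}
\newcommand{\GCt}{\widetilde{\mathrm{GC}}}
\newcommand{\GHt}{\widetilde{\mathrm{GH}}}
\newcommand{\Recto}{\mathrm{Rect}^{\circ}}
\newcommand{\cJ}{\mathcal{J}}
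\newcommand{\NE}{\mathrm{NE}}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\SE}{\mathrm{SE}}
\newcommand{\SW}{\mathrm{SW}}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Weighted pinches and torsion of order one]{Weighted pinches and torsion of order one in knot Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minus flavor of the knot Floer homology of every nontrivial knot in $S^3$ has a direct summand $\F[U]/(U)$. The same holds for every component of a link, other than a split unknot. We bound the number of these summands from below and determine gradings in which they occur. The proof attaches noncommuting matrices to the pinches of a Seifert surface drawn in a grid diagram.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be the field with two elements. The minus flavor of knot Floer homology assigns to a knot $K\subset S^3$ a bigraded module
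\[
\HFKm(K)\cong \F[U]\oplus\F[U]/(U^{k_1})\oplus\dots\oplus\F[U]/(U^{k_N}),\qquad k_i\geq 1,
\]
and $N=0$ only for the unknot. The largest exponent $k_i$ has been studied extensively. It can be arbitrarily large, and it gives lower bounds for the unknotting number and the bridge index \cite{AE,JMZ}. Much less is known about the smallest exponent. A basic question, which we know from the problem list \cite{K3}, asks whether it is always $1$. Equivalently, does the reduced knot Floer complex of a nontrivial knot always contain an arrow of length one? This is a knot-theoretic counterpart of the summand that Lin \cite{Lin} found in the Floer homology of rational homology spheres with taut foliations.

Our main result, stated in Section \ref{ssec:summands}, is that the answer is yes. As discussed in Section \ref{ssec:antecedents}, earlier arguments produce such an arrow for fibered knots, or under a parity hypothesis on the top term of knot Floer homology. Ours needs no hypothesis on the knot, and it also applies to links.

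\subsection{Summands}\label{ssec:summands}

\begin{theorem}\label{thm:main}
If $K\subset S^3$ is a nontrivial knot, then $\HFKm(K)$ has a direct summand isomorphic to $\F[U]/(U)$.
\end{theorem}

This is a special case of a more precise statement. Let $L\subset S^3$ be an oriented link with $\ell$ components. Our Seifert surfaces may be disconnected but have no closed components. We write
\[
g(L)=\min\Big\{\frac{\ell-\chi(F)}{2}\ \Big|\ F\textrm{ is a Seifert surface for }L\Big\},
\]
which is the Seifert genus when $L$ is a knot. For a component $K$ of $L$, let $\HFLm(L,K)$ be the version of link Floer homology that keeps the variable $U$ of $K$ and sets the variables of the other components to zero (see Section \ref{ssec:grid}). Thus $\HFLm(K,K)=\HFKm(K)$. Let $s_m(a)$ be the number of summands $\F[U]/(U)$ of $\HFLm(L,K)$ in Maslov grading $m$ and Alexander grading $a$. We call $K$ a \emph{split unknot} if it bounds a disk disjoint from the rest of $L$.

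\begin{theorem}\label{thm:graded}
Suppose $K$ is a component of $L$ that is not a split unknot, and let $g=g(L)$. Then for every $m$,
\[
s_m(g)+s_{m-2g+1}(1-g)\ \geq\ \dim\HFLh_m(L,g).
\]
\end{theorem}

The group $\HFLh(L,g)$ is never zero, so Theorem \ref{thm:graded} has the following consequences.

\begin{corollary}\label{cor:count}
If $K$ is a knot of genus $g>0$, then $\HFKm(K)$ has at least $\dim\HFKh(K,g)$ summands $\F[U]/(U)$. In particular, a knot that is not fibered has at least two.
\end{corollary}

\begin{corollary}\label{cor:detect}
A component $K$ of a link $L$ is a split unknot if and only if $\HFLm(L,K)$ has no summand $\F[U]/(U)$.
\end{corollary}

\subsection{Proof}\label{ssec:proof}
We deduce Theorem \ref{thm:graded} from a statement about the \emph{tilde} flavor of grid homology. Let $\gd$ be a grid diagram for $L$. Counting rectangles that cover exactly one marking, which is an $X$ on $K$, defines a chain map $\Psi$ on $\GCt(\gd)$. Using an $O$ on $K$ instead defines a chain map $\Phi$. These are the basepoint maps of \cite{Sarkar}, and their ranks on homology count the summands we are looking for. In Section \ref{ssec:flat} we show that every Seifert surface has a \emph{flat presentation}, which is a grid diagram for its boundary in which the whole surface lies face up. Our main technical result is the following.

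\begin{theorem}\label{thm:tilde}
Let $\gd$ be a flat presentation of a Seifert surface $F$ for $L$. Let $K$ be a component of $L$ that does not bound a disk component of $F$. Then, in the summand of $\GHt(\gd)$ of Alexander grading $(\ell-\chi(F))/2$,
\[
\ker\Psi_*\subset\im\Phi_*.
\]
\end{theorem}

The method bears some resemblance to the work of Baldwin, Lidman, and Wong \cite{BLW} on Lagrangian cobordisms. They break a surface into births and pinches, realize these in grid diagrams, and define maps on $\GCt$ by counting polygons that cover prescribed markings. When they check that their birth map is a chain map, the domains cancel in the usual pairs except for one horizontal and one vertical annulus, and these two cancel each other.

We also describe a Seifert surface by births and pinches, but we arrange for the annuli \emph{not} to cancel. A generator in the next-to-top Alexander grading determines a single point of $F$, and a rectangle moves this point along a path. We attach matrices $B_1,B_2\equiv 1 \pmod t$ to two of the pinches, and multiply by $B_i$ each time the path crosses the corresponding arc. Only one point moves, so the matrices need not commute. The usual pairs of domains still cancel. The annuli, however, now add up to $1$ plus the holonomy around $K$, which for a knot is
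\[
1+B_1B_2B_1B_2\equiv t^2\pmod{t^3}.
\]
A parity count in the plane lets us remove all terms of order $t$ by a change of basis. Theorem \ref{thm:tilde} is then read off from the terms of order $t^2$.

\subsection{Sharpness}
In Section \ref{sec:examples}, we show that neither term on the left side of Theorem \ref{thm:graded} can be dropped, and that a knot with many torsion summands may have only one of order one. We also explain why Theorem \ref{thm:main} fails in general $3$-manifolds. We work over $\F$ throughout, and make no claim about other coefficients.

\subsection{Antecedents}\label{ssec:antecedents}
Earlier work on this part of the knot Floer complex is mostly phrased in terms of the rank of the next-to-top group, following questions of Baldwin, Vela-Vick, and Sivek \cite[Questions 1.11 and 1.12]{BVV}; see \cite{HW,BVV,Ni22,BW,Zhu}. A bound on that rank does not by itself produce a differential, but two of these papers obtain one along the way.

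Baldwin and Vela-Vick \cite{BVV} showed that if the monodromy of a fibered knot is not right-veering, then the contact generator is killed by an arrow of length one. This gives Theorem \ref{thm:main} for fibered knots. Binns and Wan \cite{BW} recently extended their technique to a family of knots that includes non-fibered ones.

The closest work is that of Ni \cite{Ni22}. For knots, and with rational coefficients, his argument proves the inclusion $\ker\Psi_*\subset\im\Phi_*$ in a Maslov grading $m$ provided that the top group vanishes in the gradings $m\pm1$. Both this inclusion and the use of two intersecting curves on the Seifert surface come from his paper. He uses the curves through the action of first homology on the Floer homology of the zero-surgery. His hypothesis is needed to control diagonal arrows, and it can fail in every grading where the top group is nonzero (Section \ref{ssec:parity}). The weights introduced here avoid this difficulty.

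Diagrams in which the Alexander grading counts points on a Seifert surface are well known; see \cite{CHS} and, for grids, \cite[Chapters 3 and 4]{OSS}. We prove what we need about them. Table \ref{tab:comparison} summarizes the comparison.

\begin{table}[htbp]
\begin{tabular}{l|ccc}
 & \cite{BVV} & \cite{Ni22} (over $\mathbb{Q}$) & Present paper\\
\midrule
Fibered knots & yes & yes & yes\\
Top group in a single parity & no & yes & yes\\
All nontrivial knots & no & no & yes\\
Components of arbitrary links & no & no & yes\\
\bottomrule
\end{tabular}
\vspace{6pt}
\caption{Settings in which each argument produces an arrow of length one.}
\label{tab:comparison}
\end{table}

\subsection{Organization}
Section \ref{sec:back} reviews grid homology and relates summands to the basepoint maps. Section \ref{sec:proofs} proves Theorem \ref{thm:tilde} and deduces the results above. Section \ref{sec:examples} contains examples.

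\section{Background}\label{sec:back}

\subsection{Grid homology}\label{ssec:grid}
We use the conventions of \cite{OSS}; see also \cite{MOS,MOST}. A grid diagram $\gd$ of size $n$ is drawn in the square $[0,n]^2$, which we also regard as the torus $T=\R^2/n\Z^2$. It has sets $\XX$ and $\OO$ of markings at the centers of unit squares, with one of each kind in every row and column. In the planar square, join $X$ to $O$ in each column and $O$ to $X$ in each row. We call these $2n$ segments the \emph{edges}. With vertical edges passing over horizontal ones, they form a diagram of an oriented link $L$.

A \emph{state} is a set of $n$ lattice points of $T$, one on each horizontal and each vertical grid circle. A \emph{rectangle} from $\bx$ to $\by$ is an embedded rectangle in $T$ whose $\SW$ and $\NE$ corners make up $\bx\smallsetminus\by$, and whose $\NW$ and $\SE$ corners make up $\by\smallsetminus\bx$. It is \emph{empty} if its interior misses $\bx$. We write $\Recto(\bx,\by)$ for the set of empty rectangles. These are allowed to contain markings.

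For finite subsets $P,Q$ of the plane, let $\cJ(P,Q)$ be half the number of pairs in $P\times Q$ in which one point lies strictly northeast of the other, and extend $\cJ$ bilinearly. Put
\[
M_\OO(\bx)=\cJ(\bx-\OO,\bx-\OO)+1,\qquad M_\XX(\bx)=\cJ(\bx-\XX,\bx-\XX)+1.
\]
The Maslov and Alexander gradings are
\begin{equation}\label{eqn:gradings}
M=M_\OO,\qquad A=\tfrac12(M_\OO-M_\XX)-\tfrac12(n-\ell).
\end{equation}

The complex $\GCm(\gd)$ is freely generated by the states over $\F[U_1,\dots,U_n]$, where each $U_i$ has bidegree $(-2,-1)$. Its differential counts empty rectangles containing no $X$, with a factor $U_i$ for each marking $O_i$ that they contain. Setting every $U_i$ to zero gives the complex $(\GCt(\gd),\partial)$, with homology $\GHt(\gd)$. Setting to zero one variable on each component of $L$ gives a complex with homology $\HFLh(L)$. Doing so only for the components other than $K$ gives a complex with homology $\HFLm(L,K)$, on which $U$ acts as any variable belonging to $K$. These bigraded homologies are invariants of $L$ and of $(L,K)$.

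Let $\GCm_K(\gd)$ be the complex over $\F[U]$ obtained by setting $U_i=U$ for $O_i$ on $K$, and $U_i=0$ otherwise. Variables on the same component act by chain homotopic maps. Identifying two of them therefore has the effect of taking the cone of a null-homotopic map, and so
\begin{equation}\label{eqn:V}
H_*(\GCm_K(\gd))\cong\HFLm(L,K)\otimes V^{\otimes(n-\ell)},\qquad
\GHt(\gd)\cong\HFLh(L)\otimes V^{\otimes(n-\ell)}.
\end{equation}
Here $V$ has one generator in each of the bigradings $(0,0)$ and $(-1,-1)$, and the first isomorphism is $\F[U]$-linear.

We use genus detection in the following form \cite{OSgenus,Ni06}:
\begin{equation}\label{eqn:genus}
\HFLh(L,g(L))\neq0,\qquad \HFLh(L,a)=0\ \textrm{ for } |a|>g(L).
\end{equation}

Finally, we recall how pairs of rectangles fit together. The following is established in the proof that the grid differential squares to zero; see \cite[Proposition 2.10]{MOST} or \cite[Lemma 4.6.7]{OSS}.

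\begin{lemma}\label{lem:pairs}
Let $r_1\in\Recto(\bx,\by)$ and $r_2\in\Recto(\by,\bz)$, and let $\psi=r_1*r_2$ be the composite domain. Exactly one of the following holds.
\begin{enumerate}
\item[(a)] The rectangles have no common corner. Then $\psi$ has exactly one other decomposition into two empty rectangles, namely the same two in the opposite order.
\item[(b)] The rectangles have exactly one common corner. Then $\psi$ is an embedded L-shaped hexagon whose vertices are the points of $\bx\smallsetminus\bz$ and $\bz\smallsetminus\bx$. It has exactly one other decomposition, which is again of this type.
\item[(c)] We have $\bz=\bx$, and $\psi$ is a row or column of $T$. For each $\bx$, every row and column arises from exactly one such pair.
\end{enumerate}
\end{lemma}

\subsection{Basepoint maps and summands}\label{ssec:basepoint}
Fix a component $K$ of $L$. Let $\Phi$ be the endomorphism of $\GCt(\gd)$ that counts empty rectangles containing exactly one marking, which is an $O$ on $K$. Define $\Psi$ in the same way with an $X$ on $K$. They have bidegrees $(1,1)$ and $(-1,-1)$, respectively.

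\begin{lemma}\label{lem:ranks}
The maps $\Phi$ and $\Psi$ are chain maps. With $g=g(L)$,
\begin{align*}
\operatorname{rank}\big(\Phi_*:\GHt_{m-1}(\gd,g-1)\to\GHt_m(\gd,g)\big)&=s_m(g),\\
\operatorname{rank}\big(\Psi_*:\GHt_m(\gd,g)\to\GHt_{m-1}(\gd,g-1)\big)&=s_{m-2g+1}(1-g).
\end{align*}
\end{lemma}

\begin{proof}
The differential of $\GCm_K(\gd)$ is $\partial+U\Phi$ modulo $U^2$. So $\Phi$ is a chain map, and $\Phi_*$ is the associated Bockstein homomorphism. A finitely generated free bigraded complex over $\F[U]$ is a direct sum of copies of $\F[U]$ and of complexes $u\mapsto U^kv$. The Bockstein is nonzero only on the pieces with $k=1$, where it sends $u$ to $v$. The rank of $\Phi_*$ into a given bigrading is therefore the number of summands $\F[U]/(U)$ of $H_*(\GCm_K(\gd))$ in that bigrading. By \eqref{eqn:V}, in bigrading $(m,a)$ this number is
\begin{equation}\label{eqn:binom}
\sum_{j=0}^{n-\ell}\binom{n-\ell}{j}s_{m+j}(a+j).
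\end{equation}
A summand $\F[U]/(U)$ of $\HFLm(L,K)$ in Alexander grading $a$ contributes to $\HFLh(L)$ in both gradings $a$ and $a-1$. By \eqref{eqn:genus}, it follows that $s_m(a)=0$ unless $1-g\leq a\leq g$. When $a=g$, only the term $j=0$ of \eqref{eqn:binom} survives, which gives the first formula.

For the second, let $\gd'$ be obtained by reflecting $\gd$ across its main diagonal and exchanging the $X$s with the $O$s. Each of these operations reverses the orientation of the link without changing its isotopy class, so $\gd'$ also represents $(L,K)$. Reflection identifies $\GCt(\gd)$ with $\GCt(\gd')$, and carries $\Psi$ to the map $\Phi$ for $\gd'$. In particular, $\Psi$ is a chain map. By \eqref{eqn:gradings}, reflection sends the bigrading $(m,a)$ to
\[
\big(m-2a-(n-\ell),\ -a-(n-\ell)\big).
\]
The rank in question is thus given by \eqref{eqn:binom} in the bigrading
\[
\big(m-2g+1-(n-\ell),\ 1-g-(n-\ell)\big),
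\]
where only the term $j=n-\ell$ survives.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

We first draw a Seifert surface in a grid diagram. We then associate to certain rectangles a path in the surface, and use these paths to weight the rectangle counts.

\subsection{Flat presentations}\label{ssec:flat}

\begin{definition}
A \emph{flat presentation} of a Seifert surface $F$ for $L$ is a grid diagram $\gd$ for $L$, together with an orientation-preserving immersion $p:F\to(0,n)^2$ of $F$ as a surface with corners, such that
\begin{itemize}
\item $p$ maps $\partial F$ onto the oriented planar diagram of $\gd$, and
\item the corners of $F$ correspond to the markings, each marking has no other preimage, and each corner has interior angle $90^\circ$ (\emph{convex}) or $270^\circ$ (\emph{reflex}).
\end{itemize}
\end{definition}

We identify the markings with the corners of $F$, and the edges with arcs of $\partial F$.

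\begin{lemma}\label{lem:flat}
Every Seifert surface has a flat presentation.
\end{lemma}

\begin{proof}
Regard $F$ as built from the empty link by births and bands. Place the disks created by the births face up, as small disjoint rectangles in a horizontal plane, and make the bands thin. Since $F$ is oriented, each band carries a whole number of full twists. Trade each twist for a curl. The vertical projection is then an orientation-preserving immersion, and we may assume that it fails to be injective only where one band crosses another transversely.

Straighten the bands so that they run horizontally and vertically in the plane and do not turn at crossings. Wherever the horizontal band is on top, rotate a small neighborhood of the crossing by a quarter turn and straighten again. Now $\partial F$ has a rectilinear diagram with vertical edges on top, and no corner lies above or below another point of $F$. Perturb the edges so that no two are collinear. Finally, reparametrize each axis monotonically so that the edges lie at coordinates $\frac12,\dots,n-\frac12$.
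\end{proof}

Fix a flat presentation from now on. For a lattice point $q$, let $h(q)$ be the number of points of $F$ over $q$. This vanishes on the boundary of the square, so it is well defined on $T$. For a state $\bx$, put $h(\bx)=\sum_{q\in\bx}h(q)\geq0$.

\begin{lemma}\label{lem:height}
The values of $h$ at the corners of any rectangle $r$ with lattice corners satisfy
\begin{equation}\label{eqn:corners}
h(\NW)+h(\SE)-h(\NE)-h(\SW)=\#(r\cap\XX)-\#(r\cap\OO).
\end{equation}
Moreover, $A(\bx)=\frac12(\ell-\chi(F))-h(\bx)$ for every state $\bx$.
\end{lemma}

\begin{proof}
It suffices to prove \eqref{eqn:corners} for a unit square. The function $h$ is the winding number of the diagram. So $h(\NW)-h(\NE)$ is the signed count of vertical edges crossing the top of the square, and $h(\SW)-h(\SE)$ is the same count for the bottom. Their difference is the number of vertical edges that start in the square minus the number that end there. This is the right side of \eqref{eqn:corners}.

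Expanding \eqref{eqn:gradings} gives
\[
A(\bx)=\cJ(\bx,\XX-\OO)-\tfrac12\cJ(\XX+\OO,\XX-\OO)-\tfrac12(n-\ell).
\]
Apply \eqref{eqn:corners} to the parts of the square northeast and southwest of a lattice point $q$. This shows that $\cJ(q,\XX-\OO)=-h(q)$, so the first term is $-h(\bx)$. In the same way, a marking $q$ satisfies
\[
\cJ(q,\XX-\OO)=-\tfrac12\big(h(\NE)+h(\SW)\big),
\]
where the corners are those of the unit square containing $q$. Let $\sigma(q)$ be the sum of $h$ over all four corners of this square. It equals $1$ if $q$ is convex and $3$ if $q$ is reflex. By \eqref{eqn:corners}, $h(\NE)+h(\SW)$ is $(\sigma(q)-1)/2$ for an $X$ and $(\sigma(q)+1)/2$ for an $O$. The second term is therefore $\frac18\sum_q\sigma(q)$.

By the Gauss--Bonnet theorem, the number of convex corners minus the number of reflex corners is $4\chi(F)$. There are $2n$ corners in all, so $\sum_q\sigma(q)=4n-4\chi(F)$. The formula for $A(\bx)$ follows.
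\end{proof}

For a region $P\subset T$, let $F_P=p^{-1}(P)$.

\begin{lemma}\label{lem:disks}
Let $P$ be a rectangle, an embedded L-shaped hexagon, a row, or a column of $T$, containing at most two markings. If $P$ is a hexagon, suppose that $h\leq1$ at its reflex vertex. Then every component of $F_P$ is a disk.
\end{lemma}

\begin{proof}
Since $p(F)$ misses the boundary of the square, a row or column has the same preimage as a planar rectangle. In every case, then, a component $S$ of $F_P$ is a compact surface immersed in the plane, with horizontal and vertical sides. A reflex corner of $S$ is either a marking in $P$ or a point over the reflex vertex of $P$. So there are at most three of them.

Let $(u,v)$ be coordinates on the plane. Each of the four functions $\pm u\pm v$ attains its maximum on $S$ at a convex corner, and no corner serves for two of them. So there are at least four convex corners. The Gauss--Bonnet theorem gives $4\chi(S)\geq4-3>0$.
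\end{proof}

\subsection{Paths}\label{ssec:paths}
Define the \emph{load} of $r\in\Recto(\bx,\by)$ to be
\[
h(\bx)+\#(r\cap\XX)=h(\by)+\#(r\cap\OO).
\]
The two sides agree by \eqref{eqn:corners}. We define the load of a composite domain by the same formula, counting markings with multiplicity. A rectangle or domain is \emph{light} if its load is at most $1$.

A \emph{source} of $r$ is an $X$ in $r$, or a point of $F$ over its $\SW$ or $\NE$ corner. A \emph{target} of $r$ is an $O$ in $r$, or a point of $F$ over its $\NW$ or $\SE$ corner. By \eqref{eqn:corners}, $r$ has as many sources as targets. If $r$ is light, then it has either one of each or none. We call it \emph{active} in the first case and \emph{inactive} in the second.

Let $\eta(r)$ be the mod $2$ one-chain in $F_r$ consisting of
\begin{itemize}
\item the preimage of the top and bottom sides of $r$, and
\item the parts of the vertical edges of $\partial F$ that lie over $r$.
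\end{itemize}
The first piece has its endpoints over the corners of $r$, and at the points where vertical edges cross the top and bottom of $r$. The second piece has its endpoints at those same crossing points, and at the markings in $r$. Hence $\partial\eta(r)$ is the sum of the sources and targets of $r$.

If $r$ is light and active, it follows that its source and target lie in the same component of $F_r$. This component is a disk by Lemma \ref{lem:disks}. Let $\gamma(r)$ be a path in it from the source to the target. This path is unique up to homotopy, and depends only on the region $r\subset T$. If $r$ is light and inactive, let $\gamma(r)$ be empty. In either case, Lemma \ref{lem:disks} gives
\begin{equation}\label{eqn:eta}
[\gamma(r)+\eta(r)]=0\in H_1(F;\F).
\end{equation}

\begin{proposition}\label{prop:paths}
Let $\psi=r_1*r_2$ be a light domain, with $r_1\in\Recto(\bx,\by)$ and $r_2\in\Recto(\by,\bz)$. Then $r_1$ and $r_2$ are light, and $\gamma(r_1)$ and $\gamma(r_2)$ can be concatenated to form a path, possibly empty. Moreover:
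\begin{enumerate}
\item If $\bz\neq\bx$, then the paths given by the two decompositions of $\psi$ are either both empty or homotopic relative to their endpoints.
\item If $\bz=\bx$, then the path is homotopic to the edge of $\partial F$ in the row or column $\psi$, traversed from its $X$ to its $O$.
\end{enumerate}
\end{proposition}

\begin{proof}
The load of $\psi$ equals the load of $r_1$ plus $\#(r_2\cap\XX)$. It also equals the load of $r_2$ plus $\#(r_1\cap\OO)$. So both rectangles are light. If both are active, then both have load $1$, and hence $r_2$ contains no $X$ and $r_1$ contains no $O$. The target of $r_1$ and the source of $r_2$ then both lie over points of $\by$. They coincide because $h(\by)\leq1$, so the paths can be concatenated. Note that in this situation $r_1$ and $r_2$ have a common corner. We now go through the cases of Lemma \ref{lem:pairs}.

In case (a), at most one of the rectangles is active, by the last observation. Both decompositions consist of the same two regions, so they give the same path.

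In case (b), call a point of $F$ a source of $\psi$ if it is an $X$ in $\psi$ or lies over $\bx\smallsetminus\bz$. There is at most one such point. Each point of $\bx\smallsetminus\bz$ is a $\SW$ or $\NE$ corner of $r_1$ or $r_2$, so a source of $\psi$ makes one of the rectangles active. Conversely, the source of the first active rectangle is a source of $\psi$. This is clear if that rectangle is $r_1$. If it is $r_2$, then its source cannot lie over the common corner, as that would make $r_1$ active.

So the path is nonempty exactly when $\psi$ has a source, and in that case it starts there. Symmetrically, it ends at the unique point that is an $O$ in $\psi$ or lies over $\bz\smallsetminus\bx$. The two decompositions therefore give paths in $F_\psi$ with the same endpoints. The hexagon $\psi$ contains at most one $X$ and one $O$. Its reflex vertex belongs to $\bx$ or $\bz$, so $h\leq1$ there. By Lemma \ref{lem:disks}, the two paths are homotopic.

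In case (c), $\psi$ contains one $X$ and one $O$, so $h(\bx)=0$. As in case (b), the path starts at this $X$ and ends at this $O$. It lies in $F_\psi$, and so does the edge joining the two markings. Lemma \ref{lem:disks} completes the proof.
\end{proof}

\subsection{Weighted pinches}\label{ssec:weights}
Let $K$ be a component of $L$, and let $F_K$ be the component of $F$ that contains it. Suppose that $F_K$ is not a disk. Fix a horizontal edge $e_0$ of $K$. We choose one or two properly embedded arcs in $F_K$, along which the surface could be pinched. There are two cases.

\smallskip
\emph{Case I: $\partial F_K=K$.} Then $F_K$ has positive genus. Choose disjoint arcs $\delta_1,\delta_2\subset F_K$ whose endpoints alternate along $K$. Pinching along both would lower the genus by one. By an isotopy, arrange that all four endpoints lie in the interior of $e_0$. Put $k=2$.

\smallskip
\emph{Case II: $F_K$ has another boundary component.} Choose an arc $\delta_1\subset F_K$ from the interior of $e_0$ to the interior of an edge of another boundary component. Put $\delta_2=\varnothing$ and $k=1$.

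\smallskip
In both cases, we take the arcs to miss the points over lattice points, and to be transverse to the preimages of the horizontal grid circles.

Let $R=\F[t]/(t^{k+1})$, and consider the matrices
\[
E_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
E_2=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
B_i=1+tE_i\in \mathrm{SL}_2(R).
\]
Note that $B_i^2=1$. If a path $\gamma$ in $F$ crosses the arcs $\delta_{i_1},\dots,\delta_{i_s}$ in this order, let
\[
W(\gamma)=B_{i_s}\cdots B_{i_1}.
\]
A path running along $\partial F$ is understood to cross an arc when it passes one of its endpoints. A homotopy of $\gamma$ changes the sequence of crossings only by inserting or deleting a pair of consecutive equal terms. So $W(\gamma)$ depends only on the homotopy class of $\gamma$. For a light rectangle $r$, put $W(r)=W(\gamma(r))$, which is $1$ when $r$ is inactive.

\begin{lemma}\label{lem:edges}
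Traverse each edge $e$ of $K$ from its $X$ to its $O$. Then $\sum_e W(e)=t^kN$, where $N$ is the identity matrix in Case I and $N=E_1$ in Case II.
\end{lemma}

\begin{proof}
The component $K$ has an even number of edges, and all but $e_0$ have weight $1$. So the sum is $1+W(e_0)$. In Case II, this is $1+B_1=tE_1$. In Case I, $W(e_0)=Q^2$, where $Q$ is $B_1B_2$ or $B_2B_1$. Either matrix has determinant $1$ and trace $t^2$. The Cayley--Hamilton theorem gives $1+Q^2=t^2Q$, which equals $t^2$ in $R$.
\end{proof}

Let $C_j\subset\GCt(\gd)$ be spanned by the states with $h(\bx)=j$. By Lemma \ref{lem:height}, $C_0$ and $C_1$ are the summands in Alexander gradings $(\ell-\chi(F))/2$ and $(\ell-\chi(F))/2-1$. We define four $R$-linear maps between the modules $C_0\otimes R^2$ and $C_1\otimes R^2$. Each has the form
\[
\bx\otimes v\ \longmapsto\ \sum_{\by}\ \sum_{r}\ \by\otimes W(r)v,
\]
where $r$ runs over those rectangles in $\Recto(\bx,\by)$ whose markings are exactly as listed below.
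\begin{center}
\begin{tabular}{lll}
Map & From and to & Markings in $r$\\
\midrule
$\partial_W$ & $C_1\to C_1$ & none\\
$\Psi_W$ & $C_0\to C_1$ & one $X$ on $K$\\
$\Phi_W$ & $C_1\to C_0$ & one $O$ on $K$\\
$D_W$ & $C_0\to C_0$ & one $X$ and one $O$, both on $K$
\end{tabular}
\end{center}
All of these rectangles are light. A rectangle without markings between states of $C_0$ is inactive and has weight $1$. Such rectangles give the ordinary differential $\partial$ on $C_0\otimes R^2$. Modulo $t$, the first three maps reduce to $\partial$, $\Psi$, and $\Phi$, each tensored with the identity of $\F^2$.

\begin{proposition}\label{prop:relations}
These maps satisfy
\begin{gather}
\partial_W^2=0,\qquad \partial_W\Psi_W=\Psi_W\partial,\qquad \Phi_W\partial_W=\partial\Phi_W,\label{eqn:chain}\\
\Phi_W\Psi_W+\partial D_W+D_W\partial=1\otimes t^kN.\label{eqn:annuli}
\end{gather}
\end{proposition}

\begin{proof}
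The four relations concern, respectively, composites of two empty rectangles that
\begin{itemize}
\item start in $C_1$ and contain no marking;
\item start in $C_0$ and contain only one $X$ on $K$;
\item start in $C_1$ and contain only one $O$ on $K$;
\item start in $C_0$ and contain only one $X$ and one $O$, both on $K$.
\end{itemize}
All of these domains are light. Every decomposition $r_1*r_2$ of such a domain is counted exactly once in the corresponding relation, with weight $W(r_2)W(r_1)$. This needs comment only for the last relation. There, $r_1$ cannot contain the $O$ alone, since the intermediate state would then have $h=-1$. The three remaining possibilities correspond to the three terms on the left of \eqref{eqn:annuli}.

By Lemma \ref{lem:pairs} and Proposition \ref{prop:paths}(1), the decompositions of domains between distinct states cancel in pairs. What remains are the rows and columns. Each contains one $X$ and one $O$, so they appear only in the last relation, and there is one for each edge $e$ of $K$. By Proposition \ref{prop:paths}(2), the annulus containing $e$ sends $\bx\otimes v$ to $\bx\otimes W(e)v$. Now apply Lemma \ref{lem:edges}.
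\end{proof}

\subsection{Removing the linear terms}\label{ssec:gauge}
In Case I, the right side of \eqref{eqn:annuli} has order $t^2$, while the maps themselves have terms of order $t$. We remove these by a change of basis.

\begin{lemma}\label{lem:gauge}
In Case I, there are matrices $G(\bx)\in\mathrm{GL}_2(R)$, one for each state, such that every light rectangle $r$ from $\bx$ to $\by$ satisfies
\[
G(\by)^{-1}W(r)G(\bx)\equiv1\pmod{t^2}.
\]
If $r$ is inactive, then this product is exactly $1$.
\end{lemma}

\begin{proof}
For a lattice point $q$, let $a_i(q)\in\F$ count the points of $\delta_i$ lying over the horizontal segment from the left side of the square to $q$. Both ends of $p(\delta_i)$ lie on the horizontal edge $e_0$, so $p(\delta_i)$ crosses each horizontal grid line an even number of times. It follows that the number of points of $\delta_i$ over any horizontal arc of $T$ with lattice endpoints $q$ and $q'$ is $a_i(q)+a_i(q')$ modulo $2$. This includes arcs that wrap around the torus.

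Put $a_i(\bx)=\sum_{q\in\bx}a_i(q)$. The arc $\delta_i$ is disjoint from the vertical edges, so its mod $2$ intersection number with $\eta(r)$ is the sum of $a_i$ over the four corners of $r$. By \eqref{eqn:eta},
\[
\delta_i\cdot\gamma(r)=\delta_i\cdot\eta(r)=a_i(\bx)+a_i(\by).
\]
On the other hand,
\[
W(r)\equiv1+t\sum_{i=1,2}(\delta_i\cdot\gamma(r))E_i\pmod{t^2}.
\]
The first claim therefore holds with $G(\bx)=1+t\,(a_1(\bx)E_1+a_2(\bx)E_2)$. If $r$ is inactive, then $\gamma(r)$ is empty. In that case $W(r)=1$ and $a_i(\bx)=a_i(\by)$, so $G(\bx)=G(\by)$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem \ref{thm:tilde}]
In Case I, conjugate all of the maps by the automorphism $\bx\otimes v\mapsto\bx\otimes G(\bx)v$. By Lemma \ref{lem:gauge}, this leaves the differential $\partial$ on $C_0\otimes R^2$ unchanged and removes the terms of order $t$ from the other maps. It also preserves the right side of \eqref{eqn:annuli}, which is a scalar in this case. In Case II we have $k=1$, and no change is needed.

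In both cases, we now have maps satisfying \eqref{eqn:chain} and \eqref{eqn:annuli} of the form
\[
\partial+t^k\partial',\qquad \Psi+t^k\Psi',\qquad \Phi+t^k\Phi',\qquad D+t^kD',
\]
where all coefficients are $\F$-linear maps between $C_0\otimes\F^2$ and $C_1\otimes\F^2$. The coefficients of $t^k$ in the four relations are
\begin{gather*}
\partial\partial'=\partial'\partial,\qquad
\partial\Psi'+\partial'\Psi=\Psi'\partial,\qquad
\Phi\partial'+\Phi'\partial=\partial\Phi',\\
\Phi\Psi'+\Phi'\Psi+\partial D'+D'\partial=1\otimes N.
\end{gather*}

Let $c\in C_0$ be a cycle with $\Psi_*[c]=0$, and choose $b\in C_1$ with $\Psi c=\partial b$. Choose $v\in\F^2$ with $Nv\neq0$. Put $\tilde c=c\otimes v$ and $\tilde b=b\otimes v$, and let
\[
w=\Psi'\tilde c+\partial'\tilde b\ \in\ C_1\otimes\F^2.
\]
The first two relations give
\[
\partial w=\partial'\Psi\tilde c+\partial'\partial\tilde b=0.
\]
The last two give
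\begin{align*}
\Phi w&=c\otimes Nv+\Phi'\Psi\tilde c+\partial D'\tilde c+\Phi\partial'\tilde b\\
&=c\otimes Nv+(\Phi'\partial+\Phi\partial')\tilde b+\partial D'\tilde c\\
&=c\otimes Nv+\partial(\Phi'\tilde b+D'\tilde c).
\end{align*}
The maps $\partial$ and $\Phi$ act as the identity on the factor $\F^2$. We may therefore apply a linear functional on $\F^2$ that sends $Nv$ to $1$. This takes $w$ to a cycle in $C_1$ whose image under $\Phi$ is homologous to $c$. Thus $[c]\in\im\Phi_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graded}]
Choose a Seifert surface $F$ with $(\ell-\chi(F))/2=g$, and let $\gd$ be a flat presentation of it. Since $K$ is not a split unknot, it does not bound a disk component of $F$. By \eqref{eqn:V} and \eqref{eqn:genus}, we have $\GHt_m(\gd,g)\cong\HFLh_m(L,g)$. The dimension of this space is the rank of $\Psi_*$ on it plus the dimension of the kernel. The maps $\Phi_*$ and $\Psi_*$ are homogeneous, so Theorem \ref{thm:tilde} bounds the dimension of the kernel by the rank of $\Phi_*$ into this bigrading. The result now follows from Lemma \ref{lem:ranks}.
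\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:count}]
Sum the inequality of Theorem \ref{thm:graded} over $m$. The Alexander gradings $g$ and $1-g$ are distinct, so no summand is counted twice. The group $\HFKh(K,g)$ is nonzero by \eqref{eqn:genus}, and it has dimension one only if $K$ is fibered \cite{Ghiggini,Ni07}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:detect}]
If $K$ is not a split unknot, then Theorem \ref{thm:graded} and \eqref{eqn:genus} provide a summand. Conversely, suppose $K$ is a split unknot. If $L=K$, then $\HFLm(L,K)\cong\F[U]$. Otherwise, $L$ is the connected sum of $L\smallsetminus K$ with a two-component unlink containing $K$. The K\"unneth formula \cite{OSlink} then shows that $\HFLm(L,K)$ is a direct sum of two copies of $\HFLh(L\smallsetminus K)\otimes\F[U]$, which is free.
\end{proof}

\section{Examples}\label{sec:examples}

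\subsection{Torus knots}
Writing bigradings as subscripts, the right- and left-handed trefoils have
\begin{align*}
\HFKm(T_{2,3})&\cong\F[U]_{(-2,-1)}\oplus(\F[U]/(U))_{(0,1)},\\
\HFKm(T_{2,-3})&\cong\F[U]_{(2,1)}\oplus(\F[U]/(U))_{(1,0)};
\end{align*}
see \cite{OSS}. Their top groups have dimension one, and lie in Maslov gradings $0$ and $2$, respectively. Theorem \ref{thm:graded} is an equality for both. The first uses only the term $s_m(g)$, and the second uses only the term $s_{m-2g+1}(1-g)$.

More generally, the staircase description of the knot Floer complex of a torus knot \cite{OSlens} gives
\[
\HFKm(T_{q,q+1})\cong\F[U]\oplus\bigoplus_{j=1}^{q-1}\F[U]/(U^j).
\]
So Corollary \ref{cor:count} is sharp for knots with arbitrarily many torsion summands.

\subsection{Top groups of mixed parity}\label{ssec:parity}
The top groups of the Conway and Kinoshita--Terasaka knots have dimension two, and lie in two consecutive Maslov gradings \cite{OSmutation}. Cheng, Hedden, and Sarkar \cite{CHS} proved that the Poincar\'e polynomial of the top group is multiplicative, up to a shift, under Murasugi sums of minimal Seifert surfaces.

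Let $K$ be any knot obtained by such a sum from one of these two knots and an arbitrary link. Then $K$ is not fibered. Moreover, each Maslov grading in which its top group is nonzero is adjacent to another such grading. So neither \cite{BVV} nor \cite{Ni22} applies, and the rest of the knot Floer complex is not determined by the summands. Corollary \ref{cor:count} nevertheless provides at least two summands $\F[U]/(U)$.

\subsection{Other three-manifolds}
Consider the binding of the open book with page of genus $g>0$, connected boundary, and trivial monodromy. This is the Borromean knot in $\#^{2g}(S^1\times S^2)$. Its knot Floer complex has a model with zero differential \cite[Section 9]{OSknot}, so its minus flavor is free over $\F[U]$. Theorem \ref{thm:main} therefore does not extend to all null-homologous knots of positive genus. In this example, curves on the Seifert surface are homologically essential in the ambient manifold. In $S^3$ they are not, and this fact enters our proof as the parity count in Lemma \ref{lem:gauge}.

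\end{document}
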